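\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\gs}{\sigma}
\newcommand{\sF}{s^{F}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cost}{\mathsf c}
\newcommand{\Cost}{\mathsf C}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[Infinite disorder fixed point in cylinders]{Infinite disorder renormalization fixed point for the Random Field Ising Model in cylinders of dimension three and higher}
\author{Claude}
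\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random field Ising model on the cylinder $\Z\times(\Z/L\Z)^{d-1}$, $d\ge3$, at any fixed temperature below the critical temperature of the pure model and at a fixed, sufficiently small, disorder strength. We prove that, as $L\to\infty$, the cylinder splits into domains of length of order $L^{d-1}$ whose positions are determined by the disorder. The rescaled magnetization profile converges to D.~S.~Fisher's \emph{infinite disorder fixed point}: its walls are the Neveu-Pitman $\Gamma$-extrema of a Brownian motion. The threshold $\Gamma$ is the quenched surface tension of the $d$-dimensional model, and the Brownian motion is the scaling limit of the free energy difference between its two phases. Exact scaling functions for the correlations and for the equation of state follow. Results of this type were known for Ising chains in the limits of large interaction or large range.

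\bigskip
\noindent\emph{AMS subject classification (2020 MSC)}: 60K37, 82B44, 82B20, 82B28
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A small amount of quenched randomness can completely change the large scale behavior of a ferromagnet, and the new behavior can rarely be described exactly. The standard example is the Random Field Ising Model (RFIM). On a finite graph it gives to a configuration $\gs$ of $\pm1$ spins a probability proportional to
\begin{equation}\label{eq:RFIM}
\exp\Big(\beta\sum_{x\sim y}\gs_x\gs_y+\sum_x(\gep h_x+H)\gs_x\Big),
\end{equation}
where the $h_x$ are IID and centered. On $\Z^d$ with $d\ge3$ and $H=0$, the two phases of the pure model survive weak disorder. This was proven at low temperature in \cite{Imb,BK,DZ} and for every $\beta>\beta_c$ in \cite{DLX}, where $\beta_c$ is the critical point of the pure model.

We confine the model to an infinite cylinder of width $L$. There is then no long range order, and the two phases alternate along the axis. The question is how they do so when $L$ is large.
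\begin{itemize}
\item If $\gep=0$ the walls are created by thermal fluctuations, and their distance is exponentially large in $L^{d-1}$. This is the finite size scaling theory of Privman and M.~E.~Fisher \cite{PF}, proven at low temperature by Borgs and Imbrie \cite{BI}.
\item If $\gep>0$ the Imry-Ma argument \cite{IM} suggests a very different answer. Reversing a portion of length $n$ creates two walls, at a price of order $L^{d-1}$, and may gain an amount of order $\sqrt{nL^{d-1}}$ from the field. Domains should therefore have length of order $L^{d-1}$ and be pinned by the disorder. This heuristic is the basis of the phenomenological scaling analysis of \cite{SMQ}.
\end{itemize}

For the Ising \emph{chain} with large interaction there is a much finer prediction. D.~S.~Fisher, Le Doussal and Monthus \cite{FLDM} argued that the walls are distributed according to the infinite disorder fixed point of the Renormalization Group (RG) of \cite{F92,F95}. In probabilistic terms, they lie at the $\Gamma$-extrema of a Brownian path, in the sense of Neveu and Pitman \cite{NP}. Collin, Giacomin and Hu proved this for a continuum chain \cite{CGH1}, which is the starting point of the present work, and then for the discrete chain \cite{CGH2}. A description of the same kind had been obtained for the random field Kac chain with diverging range \cite{COPV,OP}. All these results concern one dimensional models in which a parameter of the Hamiltonian is sent to a limit. The extent of Fisher's universality class is singled out in \cite{CGH1} as a difficult problem.

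We show that this class contains the RFIM itself, in every dimension $d\ge3$. The temperature is any fixed temperature below the critical one, the disorder is weak but fixed, and only the width of the cylinder diverges.

The methods of \cite{CGH1,CGH2} rest on the projective action of $2\times2$ matrices and are not available here. The main difficulty is the precision that is needed. A domain has volume of order $L^{2(d-1)}$, and its free energy must be known up to $o(L^{d-1})$. This is less than the size of its fluctuations, and less than the effect of changing the boundary condition on a single cross-section. Moreover the phase that is present in one part of the cylinder has to be compared with the phase that is absent there. Our approach is to prove that freezing a whole cross-section to the sign of the surrounding phase has a deterministic price, up to the required precision. This reduces the transfer operator to a $2\times2$ matrix in the $(\max,+)$ algebra, whose entries we then identify.

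Several tools are borrowed. The Peierls argument with a reversal of the field is due to Ding and Zhuang \cite{DZ} and relies on an estimate of Chalker \cite{Cha} and of Fisher, Fr\"ohlich and Spencer \cite{FFS}. Its combination with Pisztora's coarse graining, in which good boxes screen the field, is due to Ding, Liu and Xia \cite{DLX}. We apply these ideas to the two replica representation of Chayes, Machta and Redner \cite{CMR}. The use of a phase function with bounded perimeter comes from the $L^1$ theory of phase coexistence \cite{BIV}. The results on the pure model that we quote are those of \cite{Pis,Bod05,DGR}.

\section{The model and the main results}

\subsection{The RFIM on a cylinder}\label{sec:model}

Throughout, $d\ge3$ and $\beta_c<\beta<\infty$. Under $\P$ the variables $h_x$ are IID and symmetric, with variance one and with $\E\exp(ah_x^2)<\infty$ for some $a>0$. Gaussian fields and $\pm1$ fields are both covered.

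We write $\mu^\xi_\Lambda$ and $Z^\xi_\Lambda$ for the Gibbs measure and the partition function of \eqref{eq:RFIM} in $\Lambda$, with $H=0$ and boundary condition $\xi$. We set $\Lambda_r(x):=x+[-r,r]^d$ and $\Lambda_r:=\Lambda_r(0)$. The limits of $\mu^\pm_{\Lambda_r}$ as $r\to\infty$ are denoted by $\mu^\pm$, and
\[
m:=\E\,\mu^+(\gs_0)
\]
is the spontaneous magnetization of the model on $\Z^d$.

On the cylinder $\Z\times(\Z/L\Z)^{d-1}$ we introduce
\[
S:=L^{d-1},\qquad \Sigma_n:=\{x:\,x_1=n\},\qquad M_n:=\frac1S\sum_{x\in\Sigma_n}\gs_x ,
\]
and we call $\Sigma_n$ a \emph{section}. We fix $\alpha\in\R$, the main case being $\alpha=0$, and let $\mu_L$ be the Gibbs measure on the cylinder with $H=\alpha/S$. It is unique because the system is one dimensional.

For $a<b$ and $s,s'\in\{+,-\}$ consider the segment $\{a<x_1<b\}$, with spins equal to $s$ on $\Sigma_a$ and to $s'$ on $\Sigma_b$. Let $\mu^{ss'}_{a,b}$ be its Gibbs measure and $F^{ss'}_{a,b}$ the logarithm of its partition function. All the longitudinal edges between $\Sigma_a$ and $\Sigma_b$ are counted. For $H=0$ set
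\[
\tau_L(n):=\frac1S\,\E\big[F^{++}_{0,n}-F^{+-}_{0,n}\big].
\]
We have $\exp(F^{+-}_{0,n}-F^{++}_{0,n})=\mu^{++}_{0,n}(e^{-2\beta SM_{n-1}})$. By the FKG inequality this expectation increases when the left boundary is moved away or is made negative. Together with the symmetry $(h,\gs)\mapsto(-h,-\gs)$, this shows that $\tau_L(n)\in[0,2\beta]$ and that $\tau_L(n)$ is non-increasing in $n$. The slab free energies $f^{ss'}(n):=\lim_L S^{-1}\E F^{ss'}_{0,n}$ exist by the usual argument for thermodynamic limits. So we can define the quenched \emph{surface tension}
\begin{equation}\label{eq:tau}
\tau:=\lim_{n\to\infty}\lim_{L\to\infty}\tau_L(n)=\inf_n\big(f^{++}(n)-f^{+-}(n)\big).
\end{equation}

Finally we define the effective random potential. Cut the cylinder into the cubes $\Lambda^{(j)}:=[jL,(j+1)L)\times[0,L)^{d-1}$, $j\in\Z$. Regard each of them as a subset of $\Z^d$ and set
\[
X_j:=\frac12\log\frac{Z^+_{\Lambda^{(j)}}}{Z^-_{\Lambda^{(j)}}}.
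\]
These variables are IID and symmetric. Let $W_L$ be the continuous function on $\R$ which vanishes at $0$ and is affine on each interval $[jL/S,(j+1)L/S]$, with increment $(X_j+\alpha mL)/S$ on that interval.

\subsection{Neveu-Pitman $\Gamma$-extrema and Fisher's RG fixed point}

A point $u$ is a $\Gamma$-minimum of a continuous function $w$ if there are $a<u<b$ such that $w(u)=\min_{[a,b]}w$ and $w(a),w(b)>w(u)+\Gamma$. The $\Gamma$-maxima of $w$ are the $\Gamma$-minima of $-w$. For a bilateral Brownian motion, with or without drift, these points form an alternating bi-infinite sequence \cite{NP,Fag}. Fisher's configuration equals $+1$ between a $\Gamma$-minimum and the next $\Gamma$-maximum, and $-1$ on the other intervals. We always take $\Gamma=\tau$.

To avoid discussing ties for $W_L$, we use a definition that applies to every continuous $w$. For $u<t<v$ let $\cM_t(w;u,v)$ be the smallest of the four numbers
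\begin{equation}\label{eq:margin}
w(v)-w(u)-\tau,\quad \min_{[t,v]}w-w(u),\quad w(v)-\max_{[u,t]}w,\quad \tau+\min_{[t,v]}w-\max_{[u,t]}w .
\end{equation}
We set $\sF_t(w):=s\in\{\pm1\}$ if $\cM_t(sw;u,v)>0$ for some $u<t<v$, and $\sF_t(w):=0$ if there is no such $s$. Lemma~\ref{lem:def} shows that this is unambiguous and gives Fisher's configuration for Brownian paths.

\begin{theorem}\label{th:main}
Let $d\ge3$ and $\beta>\beta_c$. There exists $\gep_0>0$, depending on $d$, $\beta$ and the law of $h_0$, such that for every $\gep\in(0,\gep_0)$ and every $\alpha\in\R$ the following holds.
\begin{enumerate}
\item We have $m>0$ and $\tau>0$, and $\vartheta^2:=\lim_L L^{-d}\Var(X_0)$ exists in $(0,\infty)$. The process $W_L$ converges in law to $W(t):=\vartheta B_t+\alpha mt$, where $B$ is a standard bilateral Brownian motion.
\item The magnetization follows Fisher's configuration of $W_L$:
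\begin{equation}\label{eq:main}
\lim_{L\to\infty}\ \sup_{n\in\Z}\ \E\,\mu_L\Big(\big|M_n-m\,\sF_{n/S}(W_L)\big|\Big)=0 .
\end{equation}
\item Under $\P\otimes\mu_L$, the pair $\big(W_L,(M_{\lfloor St\rfloor})_{t\in\R}\big)$ converges in law to $\big(W,m\,\sF(W)\big)$ in $C(\R)\times L^1_{\rm loc}(\R)$.
\end{enumerate}
\end{theorem}

Item (2) is a quenched statement. For most realizations of the field, the macroscopic profile is an explicit function of the field and has no thermal fluctuations.

\subsection{About the correlations and the equation of state}

For $\alpha=0$ the limiting domains have mean length $\tau^2/\vartheta^2$, that is $(\tau/\vartheta)^2L^{d-1}$ in lattice units. More generally, the scaling functions of the cylinder are those that Fisher's RG gives for the chain \cite{FLDM}. The dimension, the temperature and the disorder enter only through $m$, $\tau$ and $\vartheta$.

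\begin{cor}\label{cor:obs}
Under the hypotheses of Theorem~\ref{th:main}:
\begin{enumerate}
\item If $\alpha=0$ and $t\ge0$, then $\E\mu_L(M_0M_{\lfloor St\rfloor})\to m^2\,\mathcal C(t\vartheta^2/\tau^2)$, where
\[
\int_0^\infty e^{-zt}\mathcal C(t)\,dt=\frac1z-\frac2{z^2}\tanh^2\sqrt{z/2},\qquad z>0 .
\]
\item If $\alpha\ne0$ and $x:=\alpha m\tau/\vartheta^2$, then
\[
\lim_{L\to\infty}\E\mu_L(\gs_0)=m\Big(\coth x-\frac{x}{\sinh^2x}\Big).
\]
\end{enumerate}
\end{cor}

The first order transition at $H=0$ is thus rounded on the scale $L^{-(d-1)}$, and not on the exponentially small scale of the pure cylinder \cite{PF}.

\subsection{Open and related problems}

\subsubsection{About the rate of convergence}
Unlike \cite{CGH1,CGH2}, we obtain no rate in \eqref{eq:main}. The true rate should depend on the fluctuations of the free energy of a $(d-1)$-dimensional interface in a random field.

\subsubsection{About the range of parameters}
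There is no analog of Theorem~\ref{th:main} for $d=2$ at fixed $\gep>0$, since then $m=0$ \cite{AW}. For $d\ge3$ the smallness of $\gep$ is used only in Proposition~\ref{prop:peierls}. We expect the theorem to hold whenever exactly two phases coexist with positive surface tension, but we do not prove this.

\subsection{Organization of the paper and conventions}

Section~\ref{sec:simp} treats a deterministic two state model. In Section~\ref{sec:proof} we deduce the main results from Propositions~\ref{prop:sections} and~\ref{prop:segments}. These are proven in Section~\ref{sec:tech}, after the analysis of the phases in Section~\ref{sec:phases}. Appendix~\ref{sec:app} contains a Gaussian estimate.

Constants $c,C$ may depend on $d,\beta,\alpha$ and the law of $h_0$, and from Section~\ref{sec:twophases} on also on $\gep$. Distances are $\ell^\infty$ distances. We write $h(A):=\sum_{x\in A}h_x$, and $h^A$ is the field $h$ with its sign reversed on $A$. Three standard facts will be used repeatedly.

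\smallskip\noindent\emph{Concentration.} If $f$ depends on $N$ of the $h_x$ and is $a$-Lipschitz in each of them, the martingale method gives
\begin{equation}\label{eq:conc}
\P(|f-\E f|\ge t)\le2\exp\big(-ct^2/(a^2N)\big).
\end{equation}
This applies, with $a\le2\gep$, to logarithms of partition functions and of Gibbs probabilities, and to their minima and maxima. Suppose $N=O(L^d)$. Since $d\ge3$, a lower bound on $f$ that holds with probability bounded away from zero then holds for $\E f$ up to $o(S)$. For any $\theta>0$ it also holds, up to $\theta S$, outside an event of probability $\exp(-c_\theta L^{d-2})$.

\smallskip\noindent\emph{Reversal of the field} \cite{DZ}. If $F$ is the logarithm of a partition function, then
\begin{equation}\label{eq:DZ}
\P\big(|F(h^A)-F(h^{A'})|\ge t\big)\le2\exp\big(-ct^2/(\gep^2|A\triangle A'|)\big).
\end{equation}
Indeed, given the field outside $A\triangle A'$, the difference is centered and \eqref{eq:conc} applies.

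\smallskip\noindent\emph{Poincar\'e inequality.} If $Q$ is a rectangle with sides at most $n$ and $A\subset Q$, then
\begin{equation}\label{eq:poinc}
\min(|A|,|Q\setminus A|)\le\sum_{x\in Q}\Big|\ind_A(x)-\frac{|A|}{|Q|}\Big|\le Cn\,\#\{\text{edges between $A$ and $Q\setminus A$}\}.
\end{equation}

\section{The simplified model}\label{sec:simp}

In this section $\tau$ is any positive number.

\begin{lemma}\label{lem:def}
The sign $\sF_t(w)$ is well defined. If $w$ is a bilateral Brownian motion with drift and $t$ is fixed, then a.s.\ $\sF_t(w)$ is the value at $t$ of Fisher's configuration, and in particular it is not zero.
\end{lemma}

\begin{proof}
By \eqref{eq:margin}, for $u\le a\le t\le b\le v$ we have
\[
w(b)-w(a)+\tau(\ind_{a>u}+\ind_{b<v}-1)\ge\cM_t(w;u,v).
\]
Write this for $(w,u,v)$ and for $(-w,u',v')$, with $a=u\vee u'$ and $b=v\wedge v'$. The sum of the two left-hand sides is at most $0$. Hence $\cM_t(w;u,v)$ and $\cM_t(-w;u',v')$ cannot both be positive.

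For a Brownian path, $t$ a.s.\ lies strictly between two consecutive $\tau$-extrema $u<v$. Suppose that $u$ is the minimum. Then $w(v)-w(u)>\tau$, $w(u)<w<w(v)$ on $(u,v)$, and $w$ has no drop larger than $\tau$ in $[u,v]$, see \cite[Lemma B.2]{CGH1}. So the first three numbers in \eqref{eq:margin} are positive and the last one is non-negative. The last one is unchanged if $u$ and $v$ are replaced by nearby rational points, and for fixed endpoints its law has no atom. It is therefore a.s.\ positive.
\end{proof}

The \emph{simplified model} is a zero temperature chain with one spin for each point of a grid $t_{-J}<\dots<t_J$. For $s=(s_j)_{|j|\le J}$ its gain is
\begin{equation}\label{eq:Phi}
\Phi(s):=\sum_{j=-J}^{J-1}\Big(s_j\big(w(t_{j+1})-w(t_j)\big)-\tau_j^{s_j}\ind_{s_j\ne s_{j+1}}\Big)+a_-(s_{-J})+a_+(s_J),
\end{equation}
where the boundary terms $a_\pm$ are arbitrary and $|\tau^\pm_j-\tau|\le\eta$ for every $j$.

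\begin{lemma}\label{lem:stab}
Suppose that $\cM_{t_0}(s_*w;t_i,t_k)\ge g$ for a sign $s_*$ and some $-J<i<0<k<J$. Then $\Phi(s)\le\max\Phi-2(g-\eta)$ whenever $s_0\ne s_*$.
\end{lemma}

\begin{proof}
Say $s_*=+$. Let $\{a,\dots,b-1\}$ be the maximal run of minus spins that contains $0$, and reverse the spins $a\vee i,\dots,(b\wedge k)-1$. At the left end a wall disappears if $a\ge i$ and is created otherwise. At the right end a wall disappears if $b\le k$ and is created otherwise. So $\Phi$ increases by at least
\[
2\big(w(t_{b\wedge k})-w(t_{a\vee i})+\tau(\ind_{a\ge i}+\ind_{b\le k}-1)\big)-2\eta .
\]
In each of the four cases this is at least $2(g-\eta)$, by \eqref{eq:margin}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

The proof uses two propositions, valid for $0<\gep<\gep_0$. The first says that the phases of finitely many sections are selected by the probabilities of \emph{frozen} sections.

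\begin{proposition}\label{prop:sections}
Fix $k\ge1$ and $\theta>0$. Let $n_1<\dots<n_k$ depend on $L$ and have gaps at least $L$. Set
\[
\mathsf p(s):=\mu_L\big(\gs\equiv s_j\text{ on }\Sigma_{n_j}\text{ for every }j\big),\qquad \widehat s_j:=\sign M_{n_j},
\]
with $\sign0:=+$. Then, with $\P\otimes\mu_L$-probability tending to one,
\[
\max_j|M_{n_j}-m\widehat s_j|\le\theta\qquad\text{and}\qquad\log\mathsf p(\widehat s\,)\ge\max_s\log\mathsf p(s)-\theta S .
\]
\end{proposition}

The second identifies the free energies between frozen sections, now with $H=\alpha/S$.

\begin{proposition}\label{prop:segments}
The constants $m$, $\tau$ and $\vartheta$ are well defined and positive. There is $c=c(\gep)>0$ such that for small $\delta>0$, any $a=a(L)$, $b:=a+\lfloor\delta S\rfloor$ and $s=\pm$,
\begin{gather}
\limsup_{L\to\infty}\E\Big|\frac{F^{++}_{a,b}-F^{--}_{a,b}}{2S}-\big(W_L(b/S)-W_L(a/S)\big)\Big|\le e^{-c/\delta},\label{eq:diag}\\
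\limsup_{L\to\infty}\P\Big(\Big|\frac{F^{s,s}_{a,b}-F^{s,-s}_{a,b}}S-\tau\Big|>\delta^{1/4}\Big)\le e^{-c/\sqrt\delta}.\label{eq:offdiag}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By \eqref{eq:conc} the variables $L^{-d/2}X_j$ are uniformly sub-Gaussian. The walk $W_L$ makes $S/L\to\infty$ steps per unit time, each of variance $(\vartheta^2+o(1))L/S$. So (1) follows from the invariance principle for triangular arrays.

For (2), by periodicity it suffices to consider a sequence $n=n(L)\in[0,L)$. Fix $\zeta>0$. By Lemma~\ref{lem:def} there are $T,g>0$ such that, with probability larger than $1-\zeta$, we have $\cM_0(s_*W;u,v)>2g$ for some sign $s_*$ and some $-T<u<0<v<T$. This is an open condition on the path. For $\delta>0$ set
\[
J:=\lceil 2T/\delta\rceil,\qquad n_j:=n+j\lfloor\delta S\rfloor,\qquad t_j:=n_j/S\qquad(|j|\le J).
\]
We use (1), including the tightness of the modulus of continuity of $W_L$. If $\delta$ is small and $L$ is large, then with probability at least $1-2\zeta$ there are $s_*$ and $-J<i<0<k<J$ such that
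\begin{equation}\label{eq:robust}
\cM_{t_0}(s_*W_L;t_i,t_k)>g .
\end{equation}
In this case $\sF_{t_0}(W_L)=s_*$.

Freezing the sections $\Sigma_{n_j}$ decouples the segments between them. Hence
\[
\log\mathsf p(s)=\sum_{j=-J}^{J-1}F^{s_js_{j+1}}_{n_j,n_{j+1}}+\sum_{|j|\le J}s_j\big(\gep h(\Sigma_{n_j})+\alpha\big)+A_-(s_{-J})+A_+(s_J)
\]
for some functions $A_\pm$ that depend on $h$. The second sum is $O(\sqrt S)$ in probability. In the first sum write
\[
F^{ss'}=\tfrac12(F^{++}+F^{--})+\tfrac s2(F^{++}-F^{--})-(F^{s,s}-F^{s,-s})\ind_{s\ne s'},
\]
and apply \eqref{eq:diag} and \eqref{eq:offdiag} to each of the $2J$ segments. For $\delta$ small and $L$ large we find that, with probability at least $1-\zeta$,
\[
\max_s|S^{-1}\log\mathsf p(s)-\Phi(s)|\le\delta ,
\]
where $\Phi$ has the form \eqref{eq:Phi} with $w=W_L$ and $\eta=\delta^{1/4}$.

By Proposition~\ref{prop:sections} with $\theta=\delta$, outside a further event of vanishing probability we have $\Phi(\widehat s\,)\ge\max\Phi-3\delta$ and $|M_n-m\widehat s_0|\le\delta$. If $2(g-\delta^{1/4})>3\delta$, then \eqref{eq:robust} and Lemma~\ref{lem:stab} force $\widehat s_0=s_*$. The upper limit of the expectation in \eqref{eq:main} is thus at most $\delta+6\zeta$, and (2) follows.

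The condition $\sF_t(w)=s\neq0$ is open in $w$. So $w\mapsto\sF(w)\in L^1_{\rm loc}$ is continuous at every $w$ for which $\sF(w)\neq0$ almost everywhere. By Lemma~\ref{lem:def} this is a.s.\ the case for $W$, and (3) follows from (1) and (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obs}]
By \eqref{eq:main} and the openness just mentioned, the two limits are $m^2\E[\sF_0(W)\sF_t(W)]$ and $m\E[\sF_0(W)]$.

The $1$-extrema of $B$ form a stationary renewal process whose gaps have mean one and Laplace transform $f(z)=1/\cosh\sqrt{2z}$ \cite{NP}. Its $k$-th positive point has Laplace transform $f^{k-1}(1-f)/z$. So the Laplace transform of $\mathcal C$ is $1/z-2(1-f)/(z^2(1+f))$, and (1) follows by scaling.

For (2) we use the pathwise identity $\sF_0=\sign(\widehat l+\widehat r\,)$ of \cite[Lemma 3.2]{CGH1}. Here $\widehat l$ and $\widehat r$ are the values at time $0$ of the stationary processes obtained by reflecting $2W(t)$ and $-2W(-t)$ in $[-\tau,\tau]$. They are independent, with density proportional to $e^{xl/\tau}$ on $[-\tau,\tau]$. So $(\widehat l+\widehat r\,)/\tau$ has density $x^2e^{xy}(2-|y|)/(4\sinh^2x)$ on $[-2,2]$. The mean of its sign is $(\sinh2x-2x)/(2\sinh^2x)$, as claimed.
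\end{proof}

\section{Analysis of the coarse grained phases}\label{sec:phases}

In this section $H=0$. We work on $\Z^d$ or on a torus
\[
V:=(\Z/\ell\Z)\times(\Z/L\Z)^{d-1},\qquad L\le\ell\le S,
\]
with $L$ large. The Gibbs measure of the torus is $\mu_V$, and its partition function is $Z(h)=e^{F(h)}$. A set is $*$-connected if it is connected when sites at distance one are declared adjacent.

\subsection{Two replicas, good sites and contours}

Given two spin configurations $\gs,\gs'$ we draw three conditionally independent edge percolations.
\begin{itemize}
\item An edge $xy$ with $\gs_x=\gs_y$ is open in $\omega$ with probability $1-e^{-2\beta}$, and the other edges are closed. This is the Edwards-Sokal coupling.
\item The configuration $\omega'$ is obtained from $\gs'$ in the same way.
\item An edge with $\gs_x=\gs_y=-\gs'_x=-\gs'_y$ is \emph{red} with probability $1-e^{-4\beta}$, and no other edge is red.
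\end{itemize}
Let $\gs,\gs'$ be independent samples of two Gibbs measures with the same field. Given the set $\{\gs\ne\gs'\}$ and the spins outside it, $\gs$ is on this set an Ising model with coupling $2\beta$ and no field, and the red edges are its Edwards-Sokal edges \cite{CMR}. Consequently:
\begin{equation}\label{eq:swap}
\begin{minipage}{0.82\textwidth}
exchanging $\gs$ and $\gs'$ on the red cluster of a given site, when this cluster is finite, preserves the joint law of $\gs$, $\gs'$ and the red edges.
\end{minipage}
\end{equation}

Let $K$ be a large integer. A site $x$ is \emph{regular} for $\omega$ if the restriction of $\omega$ to $\Lambda_K(x)$ has a cluster which touches all the faces of this box and contains every open path in the box of diameter at least $K$. We call it the crossing cluster. The \emph{label} $\lambda_x$ is the spin of the crossing cluster if $x$ is regular, and $\lambda_x:=\gs_x$ otherwise. The label $\lambda'_x$ is defined likewise from $(\gs',\omega')$. The crossing clusters of adjacent regular sites intersect, so their labels agree. If $x$ is regular and is joined in $\omega$ to the boundary $\partial\Lambda_K(x)$ of its box, then $\gs_x=\lambda_x$.

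For $\gep=0$ the law of $\omega$ is the FK-Ising measure. We quote three results on the pure model, all valid for $d\ge3$ and $\beta>\beta_c$.
\begin{enumerate}
\item[(F1)] Under the FK measure on $\Lambda_{2K}$ with any boundary condition, $0$ is regular with probability at least $1-e^{-cK}$ \cite{Pis,Bod05}; see \cite[(3.1)]{DGR}.
\item[(F2)] Under the FK measure on $\Lambda_{2n}$ with any boundary condition, the law of $\omega$ in $\Lambda_n$ is within $Ce^{-cn}$, in total variation, of its infinite volume law. This is \cite[Corollary 1.4]{DGR} for free and wired conditions, and follows for the others by monotone coupling.
\item[(F3)] In the plus state, the covariance of $\gs_x$ and $\gs_y$ is at most $e^{-c|x-y|}$ \cite[Theorem 1.1]{DGR}.
\end{enumerate}

A site $x$ is \emph{good} if
\begin{enumerate}
\item[(G1)] all the sites of $\Lambda_K(x)$ are regular for $\omega$ and for $\omega'$, and
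\item[(G2)] either $\lambda_x\ne\lambda'_x$, or no red path joins $x$ to $\partial\Lambda_K(x)$.
\end{enumerate}
Otherwise it is \emph{bad}. Under (G1), each site of $\Lambda_K(x)$ either is connected to the crossing cluster of $x$, or belongs to a \emph{small} cluster, which has diameter less than $2K$ and lies in the interior of $\Lambda_{2K}(x)$.

Set $\mathsf g_x(\omega,\omega'):=1$ if (G1) fails. Otherwise let $\mathsf g_x(\omega,\omega')$ be the probability that (G2) fails when both crossing clusters have spin $+$ and the small clusters have independent uniform spins. The value would be the same with $-$ in place of $+$. The function $\mathsf g_x$ depends only on the edges of $\Lambda_{2K}(x)$.

\begin{lemma}\label{lem:g}
If $\omega$ and $\omega'$ are independent FK configurations on $\Lambda_{4K}(x)$, with any boundary conditions, then the mean of $\mathsf g_x$ is at most $Ce^{-cK}$.
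\end{lemma}

\begin{proof}
By (F2) we may assume that $(\gs,\omega)$ and $(\gs',\omega')$ are independent samples of the pure plus state. By (F1), (G1) fails with probability at most $Ce^{-cK}$. Given $\omega,\omega'$ satisfying (G1), both crossing clusters have spin $+$ with probability at least $1/4$, independently of the small clusters. So the rest of the mean is at most four times the probability of a red path from $x$ to $\partial\Lambda_K(x)$.

In a finite volume with plus boundary conditions, \eqref{eq:swap} shows that the mean of $(\gs_x-\gs'_x)(\gs_y-\gs'_y)$ is four times the probability of a red path from $x$ to $y$. This mean is twice the covariance of $\gs_x$ and $\gs_y$. We pass to infinite volume, apply (F3), and sum over $y\in\partial\Lambda_K(x)$.
\end{proof}

Consider the edges across which $\lambda$ changes sign, and link two of them when they belong to a common unit square. The resulting components are the \emph{contours} of $\lambda$. The endpoints of the edges of a contour are all bad, and they form a $*$-connected set. Every unit square contains an even number of edges of a given contour. Hence a finite contour in $\Z^d$, or a contour of diameter less than $L/4$ in $V$, is the edge boundary of a set contained in the smallest box around it. This set is the \emph{interior} of the contour. To \emph{erase} the contour is to reverse $\lambda$ in its interior. This removes the contour and leaves the other contours unchanged.

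\subsection{The Peierls estimate}

Let $N_R$ be the number of bad sites of $V$ whose $*$-connected cluster of bad sites has at least $R$ elements. Set $p:=2d^2$.

\begin{proposition}\label{prop:peierls}
There are $K$, $\gep_0$, $c$ and $C$ such that for $\gep<\gep_0$, $L$ large, $L\le\ell\le S$ and $1\le R\le\sqrt L$,
\[
\E\log\mu_V^{\otimes2}\big(e^{cN_R}\big)\le C\big(|V|R^{-p}+\sqrt{|V|}\big).
\]
\end{proposition}

\begin{proof}
Partition $V$ into a grid of blocks with sides in $[10K,20K]$. Distances between blocks are measured in this grid. A block is bad if it contains a bad site, and two bad blocks are linked if their distance is at most $2$. Let $\boldsymbol\gamma$ be the union of the components of bad blocks that have at least $R':=\lceil R/(20K)^d\rceil$ blocks. Writing $|\boldsymbol\gamma|$ for its number of blocks, we have $N_R\le(20K)^d|\boldsymbol\gamma|$.

Fix a possible value $\gamma$ of $\boldsymbol\gamma$. Let $U$, respectively $G$, be the set of sites of the blocks within distance $1$, respectively $2$, of $\gamma$. Let $\mathcal A(\gamma)$ be the family of unions of connected components of $V\setminus\gamma$, so that $|\mathcal A(\gamma)|\le2^{2d|\gamma|+1}$. We claim that
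\begin{equation}\label{eq:peierls}
\mu_V^{\otimes2}(\boldsymbol\gamma=\gamma)\le\zeta^{|\gamma|/3^d}\exp\Big(4\gep\sum_{x\in G}|h_x|\Big)\Big(\sum_{A\in\mathcal A(\gamma)}e^{F(h^A)-F(h)}\Big)^2,
\end{equation}
where $\zeta:=C(20K)^de^{-cK}$.

\smallskip\noindent\emph{Step 1: aligning the phases around $\gamma$.}
Consider a configuration of the edges not contained in $U$, together with a spin configuration on $V\setminus G$. Call this pair \emph{safe} if, whatever the states of the edges in $U$, no open path joins two sites of $V\setminus G$ with opposite spins. We show that if $\boldsymbol\gamma=\gamma$ then $(\omega,\gs^A)$ is safe for some $A\in\mathcal A(\gamma)$, where $\gs^A$ is $\gs$ reversed on $A$.

Each contour of $\lambda$ lies in a single component of bad blocks. The contours outside $\gamma$ have diameter $O(K\sqrt L)$. Erase them, and call the result $\varphi$. Then $\varphi$ changes sign only across edges contained in $\gamma$, so $A:=\{x\notin\gamma:\varphi_x=-1\}$ belongs to $\mathcal A(\gamma)$. Moreover $G\setminus\gamma$ contains no bad site, so $\lambda\varphi$ does not change sign across any edge that touches $G$.

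Now modify $\omega$ in $U$ arbitrarily. An open path between two sites of $V\setminus G$ splits into pieces whose endpoints $x,y$ are outside $G$ and whose other sites are in $G$. If a piece uses no edge of $U$, then it is open in the original $\omega$ and $\varphi$ is constant along it. So $\varphi_x\gs_x=\varphi_y\gs_y$. If it uses an edge of $U$, then it begins and ends with paths of diameter at least $K$ that are open in the original $\omega$. The sites $x$ and $y$ are regular, because they are adjacent to good sites. Hence $\gs_x=\lambda_x$ and $\gs_y=\lambda_y$. Since $\lambda\varphi$ is constant along the piece, we get $\varphi_x\gs_x=\varphi_y\gs_y$ again. Thus $(\omega,\gs^A)$ is safe. In the same way $(\omega',\gs'^{A'})$ is safe for some $A'\in\mathcal A(\gamma)$.

\smallskip\noindent\emph{Step 2: proof of \eqref{eq:peierls}.}
Let $\tilde h$ be $h$ set to zero on $G$. Replacing $h$ by $\tilde h$ changes the weight of each replica by a factor at most $\exp(\gep\sum_G|h_x|)$. Choose blocks $\mathsf b_1,\dots,\mathsf b_k$ of $\gamma$ at mutual distance at least $2$, with $k\ge|\gamma|/3^d$. Their $4K$-neighborhoods are disjoint and contained in $U$. Fix $A$ and $A'$. We bound the total weight, in the field $\tilde h$, of the configurations for which $(\omega,\gs^A)$ and $(\omega',\gs'^{A'})$ are safe and all the $\mathsf b_i$ are bad.

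Condition on $\omega$, $\omega'$, the spins outside $G$, and the spins of the clusters of diameter at least $2K$. The remaining clusters carry no field, so their spins are independent and uniform. The events that the $\mathsf b_i$ are bad are then independent. Their joint probability is at most $\prod_i\sum_{x\in\mathsf b_i}\mathsf g_x$.

After summing over the spins in $G$, the Edwards-Sokal weight of a replica is a constant times
\[
(e^{2\beta}-1)^{|\omega|}\ 2^{\#\{\text{clusters contained in }G\}}\ \exp\Big(\gep\sum_{x\notin G}h_x\gs_x\Big),
\]
multiplied by the indicator that no open path joins opposite spins of $V\setminus G$. We drop this indicator. As a function of the edges of $U$, the displayed expression is proportional to a pure FK measure with some boundary condition. Safety does not depend on these edges. So Lemma~\ref{lem:g}, applied around one block at a time, allows us to replace $\prod_i\sum_{x\in\mathsf b_i}\mathsf g_x$ by $\zeta^k$.

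Finally change variables from $\gs$ to $\gs^A$, which turns $\tilde h$ into $\tilde h^A$. By safety, the new spins are compatible with $\omega$ for every choice of the edges in $U$. The sum that remains is therefore at most $Z(\tilde h^A)Z(\tilde h^{A'})$. Restoring the field on $G$ and summing over $A,A'$ gives \eqref{eq:peierls}.

\smallskip\noindent\emph{Step 3: summing over $\gamma$.}
Set
\[
Y_\gamma:=2\max_{A\in\mathcal A(\gamma)}\big(F(h^A)-F(h)\big)+4\gep\sum_{x\in G}|h_x|
\]
and $z:=e^22^{4d}\zeta^{1/3^d}$. By \eqref{eq:peierls},
\[
\mu_V^{\otimes2}\big(e^{|\boldsymbol\gamma|}\big)\le4\exp\Big(\max_\gamma(Y_\gamma-|\gamma|)\Big)\sum_\gamma z^{|\gamma|}.
\]
At most $C^n$ linked sets of $n$ blocks contain a given block, with $C=C(d)$. We fix $K$ so large that
\[
\sum_\gamma z^{|\gamma|}\le\exp\Big(|V|\sum_{n\ge R'}(Cz)^n\Big)\le\exp\big(|V|e^{-R'}\big).
\]

It remains to bound $\E\max_\gamma(Y_\gamma-|\gamma|)$. Let $N_0:=|V|R'^{-p}+\sqrt{|V|}$, and let $Y(N)$ be the maximum of $Y_\gamma$ over all $\gamma$ with $|G|\le N$. Every connected component of $G$ has at least $R'$ sites. Every boundary edge of a set $A\in\mathcal A(\gamma)$ touches $G$, and the same is true of every subset of $G$. Also $\sum_G|h_x|=h(A_+)-h(A_-)$ for two subsets $A_\pm$ of $G$.

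We use Talagrand's comparison theorem \cite{Tal}: if the increments of a centered process are sub-Gaussian with respect to the canonical distance of a Gaussian process, then its expected maximum is at most a constant times that of the Gaussian process. By \eqref{eq:conc} and \eqref{eq:DZ} it applies to $F(h^A)-F(h)$ and to $\pm\gep h(A)$. Together with Lemma~\ref{lem:gauss} it gives
\[
\E Y(N)\le C\gep N\qquad\text{for }N\ge N_0 .
\]
By \eqref{eq:conc} we also have $\Var Y(N)\le C|V|$. Note that $|\gamma|\ge a|G|$ with $a:=(100K)^{-d}$, and choose $\gep_0\le1$ with $C\gep_0\le a/4$. Then
\[
\E\max_\gamma(Y_\gamma-|\gamma|)\le\E Y(N_0)+\sum_{j\ge1}\E\big(Y(2^jN_0)-a2^{j-1}N_0\big)_+\le CN_0+\sum_{j\ge1}\frac{C|V|}{2^jN_0}.
\]
The right-hand side is at most $CN_0$, and the proof is complete.
\end{proof}

From now on $K$ and $\gep\in(0,\gep_0)$ are fixed.

\subsection{There are exactly two phases}\label{sec:twophases}

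A \emph{joint state} is a translation invariant law $\Q$ of $(h,\gs)$ on $\Z^d$ such that $h$ has law $\P$ and, given $h$, the law of $\gs$ is a Gibbs measure. The states $\Q^\pm:=\P\otimes\mu^\pm$ are exchanged by $(h,\gs)\mapsto(-h,-\gs)$.

They are also mixing. Indeed, let $f,g$ be non-negative increasing local functions of $\gs$, and let $g_x$ be the translate of $g$. For large $k$ and $|x|>2k+1$, the FKG inequality gives
\[
\mu^+(f)\mu^+(g_x)\le\mu^+(fg_x)\le\mu^+_{\Lambda_k}(f)\,\mu^+_{\Lambda_k(x)}(g_x).
\]
The mean difference between the two bounds vanishes as $k\to\infty$, and $\P$ is mixing.

For $\gep=0$ the next statement is a theorem of Bodineau \cite{Bod06}.

\begin{proposition}\label{prop:two}
Every joint state is a convex combination of $\Q^+$ and $\Q^-$, and $m>0$.
\end{proposition}

\begin{proof}
The ergodic components of a joint state are joint states, because $\P$ is ergodic and invariant events are a.s.\ tail events. So let $\Q$ be an ergodic joint state. Given $h$, sample $\gs'$ from $\mu^+$, independently of $\gs$.

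Restrict $(\gs,\gs')$ to a cube of side $L$, which we identify with the torus $V$ for $\ell=L$. Given $h$, this restriction has density at most $e^{CS}$ with respect to $\mu_V^{\otimes2}$. By Jensen's inequality and Proposition~\ref{prop:peierls}, the mean of $N_R$ is at most $C(S+L^dR^{-p})$. Letting $L\to\infty$, we see that in $\Z^d$ the origin belongs to a bad $*$-cluster of at least $R$ sites with probability at most $CR^{-p}$.

The \emph{hull} of a bad cluster is its union with the finite components of its complement. Since $p>d$, the Borel-Cantelli lemma shows that a.s.\ all bad clusters are finite and every site lies in finitely many hulls. Let $\varphi^{(n)}$ be obtained from $\lambda$ by erasing the contours with fewer than $n$ edges. The interior of a contour is contained in a hull. Hence $\varphi^{(n)}$ converges pointwise to a configuration without contours, that is to a constant.

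This constant is a translation invariant function of $(\gs,\omega)$. The pair $(\gs,\omega)$ is ergodic, being a factor of the product of $\Q$ with an IID field. So the constant is a deterministic sign $\chi(\Q)$. It is reversed by $(h,\gs)\mapsto(-h,-\gs)$. In particular $\Q^+\ne\Q^-$, which means that $m>0$.

By symmetry it remains to show that $\chi(\Q)=\chi(\Q^+)$ implies $\Q=\Q^+$. Assume the former, and suppose that there is an infinite red path. By (G2), each of its sites $x$ is bad or has $\lambda_x\ne\lambda'_x$. In the second case $x$ is in the interior of a contour of $\lambda$ or of $\lambda'$. So the path stays in the union of the hulls.

Take a maximal hull containing the first site of the path, say the hull of the cluster $\mathcal B$. The path leaves it along an edge $xy$, with $x\in\mathcal B$ and $y$ good. The site $y$ lies in a finite component of the complement of another bad cluster $\mathcal B'$. This component contains $x$. It therefore contains all of $\mathcal B$, because no site of $\mathcal B'$ is $*$-adjacent to $\mathcal B$. This contradicts maximality.

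All red clusters are thus finite. By \eqref{eq:swap}, $\gs_x$ and $\gs'_x$ have the same conditional mean given $h$, for every $x$. Since $\mu^+$ dominates every Gibbs measure, we conclude that $\Q=\Q^+$.
\end{proof}

\subsection{The phase function}

For $\varphi\in\{\pm1\}^V$ let $|\partial\varphi|$ be the number of edges across which $\varphi$ changes sign. We denote relative entropy by $\operatorname{Ent}(\cdot|\cdot)$. The letter $X$ stands for a uniform site of $V$, independent of everything else.

\begin{proposition}\label{prop:phase}
Let $L\to\infty$ and $\ell=\ell(L)\in[L,S]$. Let $\nu$ be a probability on $\{\pm1\}^V$, depending on $L$ and on the disorder, with $\cH:=\E\operatorname{Ent}(\nu|\mu_V)=O(S)$. Then $(h,\gs)$, with law $\P\otimes\nu$, can be coupled with a random $\varphi\in\{\pm1\}^V$ in such a way that
\begin{enumerate}
\item $\E|\partial\varphi|\le C(\cH+\sqrt{|V|})$;
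\item $(\varphi_Xh_{X+\cdot}\,,\ \varphi_X\gs_{X+\cdot})$ converges locally in law to $\Q^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $h$, let $\gs'$ be an independent sample of $\mu_V$. The entropy inequality and Proposition~\ref{prop:peierls} give, for $R\le\sqrt L$,
\begin{equation}\label{eq:NR}
\E N_R\le C\big(\cH+|V|R^{-p}+\sqrt{|V|}\big).
\end{equation}
Define $\varphi^{(n)}$ as in the previous proof, and set $\varphi:=\chi(\Q^+)\varphi^{(n_L)}$ with $n_L:=\lceil L^{1/d}\rceil$. The contours with at least $n$ edges have at most $dN_{n/d}$ edges in total. Since $|V|n_L^{-p}\le1$, (1) follows from \eqref{eq:NR}.

A contour whose number of edges is in $[R,2R)$ has an interior of size at most $CR^d$. We sum over $R=2^jn\le n_L$ and use $(\cH+\sqrt{|V|})/|V|=O(1/L)$. For fixed $n\ge d$ this gives
\begin{equation}\label{eq:local}
\P\big(\varphi^{(n)}_X\ne\varphi^{(n_L)}_X\big)\le C\sum_RR^{d-1}\big(R^{-p}+O(1/L)\big)\le\frac Cn+o(1).
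\end{equation}

Next, every local limit point of the law of $(h_{X+\cdot},\gs_{X+\cdot})$ is a joint state. Translation invariance and the law of $h$ are clear. For the Gibbs property fix a box $\Lambda$, and split its translates in $V$ into boundedly many families of disjoint, non-adjacent boxes. Given the spins outside the boxes of one family, $\mu_V$ is a product measure. So the conditional relative entropies of $\nu$ in these boxes add up to at most $\operatorname{Ent}(\nu|\mu_V)$, whose mean is $o(|V|)$. By Pinsker's inequality, the DLR equation in $\Lambda$ holds in the limit.

By Proposition~\ref{prop:two} the limit point is a mixture of $\Q^+$ and $\Q^-$. Under $\Q^\pm$ we have $\chi(\Q^+)\varphi^{(n)}_0\to\pm1$ a.s.\ as $n\to\infty$. Since $\varphi_0^{(n)}$ is a local function of $(\gs,\omega)$, (2) follows from \eqref{eq:local}.
\end{proof}

The proposition applies to the Gibbs measure of $\ell$ consecutive sections of the cylinder, with $|H|\le|\alpha|/S$ and with any boundary condition, even one that depends on $h$. Indeed, when these sections are closed into a torus the exponent in \eqref{eq:RFIM} changes by at most $(3\beta+|\alpha|)S$, so that
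\begin{equation}\label{eq:entbc}
\cH\le(6\beta+2|\alpha|)S .
\end{equation}
By convexity the same holds for the marginal of $\mu_L$ on these sections.

\section{Proof of the main technical results: Propositions \ref{prop:sections} and \ref{prop:segments}}\label{sec:tech}

This section involves an auxiliary integer $r$. We write $o(1)$ for a deterministic quantity that vanishes when first $L\to\infty$ and then $r\to\infty$, and $o(S)$ for $o(1)S$. In a relation whose other terms do not depend on $r$, this has the usual meaning as $L\to\infty$.

\subsection{The price of freezing}

Let $\Pi_r:=\Lambda_r\cap\{x_1=0\}$. We call its translates and rotations \emph{plates}. Set
\[
\cost(h,\gs):=-\frac1{|\Pi_r|}\log\mu^\gs_{\Lambda_r}\big(\text{all the spins of }\Pi_r\text{ are }+\big).
\]
This function is non-increasing in $\gs$, and it changes by at most $4\beta/|\Pi_r|$ when one boundary spin is reversed. Given all the other spins, $\gs_x$ takes each value with probability at least $e^{-b_x}$, where $b_x:=4d\beta+1+2\gep|h_x|$. So $\cost$ lies between $0$ and the average of $b_x$ over $\Pi_r$. In particular it is bounded in $L^2$, uniformly in $r$.

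\begin{lemma}\label{lem:kappa}
The sequences $\kappa_r:=\E\,\cost(h,+)$ and $\kappa'_r:=\Q^+(\cost)$ converge to the same limit $\kappa$.
\end{lemma}

\begin{proof}
We have $\kappa_r\le\kappa_r'$, so it suffices to show that $\limsup\kappa'_r\le\liminf\kappa_r$. Let $r'\gg r$ and $\mu:=\mu^+_{\Lambda_{r'}}$. Choose disjoint, non-adjacent translates of $\Lambda_r$, centered on $\Pi_{r'}$ and at distance at least $2r$ from $\partial\Lambda_{r'}$, whose plates cover a fraction $1-O(1/r)-O(r/r')$ of $\Pi_{r'}$. Let $\cost_j$ be the corresponding translates of $\cost$, let $f:=|\Pi_r|\sum_j\cost_j$, and let $E$ be the event that all these plates are $+$.

Given the spins outside the small boxes, $E$ has probability $e^{-f}$. Hence $\mu(e^f|E)=1/\mu(E)$, and Jensen's inequality gives
\[
|\Pi_{r'}|\,\kappa_{r'}\ge-\E\log\mu(E)\ge|\Pi_r|\sum_j\E\,\mu(\cost_j|E).
\]
The measure $\mu(\cdot|E)$ dominates $\mu^+$. Couple them monotonically, and let $y$ be a site adjacent to a small box, with $|y_1|=k\ge1$. The two spins at $y$ differ with averaged probability at most $\E\mu^+_{\Lambda_{k-1}}(\gs_0)-m$, which vanishes as $k\to\infty$. So the mean number of disagreements around a small box is negligible with respect to $|\Pi_r|$. Therefore $\E\mu(\cost_j|E)\ge\kappa'_r-\eta_r$, where $\eta_r\to0$. Let $r'\to\infty$ and then $r\to\infty$.
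\end{proof}

A \emph{face} is a rectangle contained in a hyperplane $\{x_i=\text{const}\}$. A section is regarded as a face with sides $L$. For $x$ in a face and $s=\pm$, let $\cost^s_x$ be $\cost$ evaluated at $(sh,s\gs)$, recentered at $x$ and with the plate parallel to the face. Let $\underline\cost^s_x\le\cost^s_x$ be the same quantity with $\gs\equiv s$. It depends only on $h$ and has mean $\kappa_r$.

Let $\mu$ be a Gibbs measure, with $|H|\le|\alpha|/S$, in a region of a cylinder or of a torus. A \emph{pattern} $(P,u)$ is a disjoint union $P$ of faces in this region, with $|P|\ge S$, together with $u\in\{\pm1\}^P$ that is constant on each face. Let $P^\circ$ be the set of sites of $P$ that are within distance $5r$ of another face, of the relative boundary of their own face, or of the complement of the region. All our patterns satisfy $|P^\circ|=o(|P|)$.

\begin{lemma}\label{lem:freeze}
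For every pattern there is $Y=Y(h)\ge0$ such that, for every event $E$ determined by the spins at distance larger than $r$ from $P$,
\begin{equation}\label{eq:freeze}
e^{-Y}\mu\Big(\ind_E\exp\Big(-\sum_{x\in P\setminus P^\circ}\cost_x^{u_x}\Big)\Big)\le\mu\big(E,\ \gs=u\text{ on }P\big)\le e^{-\kappa|P|+Y}\mu(E).
\end{equation}
Moreover $\E Y=o(|P|)$, and $Y\le o(|P|)$ outside an event of probability $2e^{-c_rS}$.
\end{lemma}

\begin{proof}
Assume first that $H=0$. For $z\in[0,2r+2)^d$, call \emph{centers} the sites of $P\setminus P^\circ$ whose coordinates along their face agree with those of $z$ modulo $2r+2$. The boxes $\Lambda_r(x)$ around the centers are disjoint and non-adjacent. Given the spins outside these boxes, $\gs$ agrees with $u$ on all their plates with probability exactly
\[
\exp\Big(-|\Pi_r|\sum_{\text{centers}}\cost_x^{u_x}\Big).
\]
For an upper bound we replace $\cost$ by $\underline\cost$. For a lower bound we pay in addition a factor $e^{-b_y}$ for each site $y\in P$ not covered by the plates.

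Now average the exponents over $z$, using the convexity of the exponential for the lower bound. The sum $|\Pi_r|\sum_{\text{centers}}$ becomes $q\sum_{P\setminus P^\circ}$, with $q:=|\Pi_r|/(2r+2)^{d-1}\in[1-C/r,1]$. The uncovered sites contribute $Y_1:=\sum_yw_yb_y$, where $w_y\in[0,1]$ and $\sum_yw_y=|P|-q|P\setminus P^\circ|$. So \eqref{eq:freeze} holds with
\[
Y:=\max\Big(Y_1,\ \kappa|P|-q\sum_{x\in P\setminus P^\circ}\underline\cost_x^{u_x}\Big).
\]
Both terms have mean $o(|P|)$ by Lemma~\ref{lem:kappa}. They depend on at most $C_r|P|$ fields and are $C_r$-Lipschitz in each, so \eqref{eq:conc} gives the claims on $Y$. A uniform field changes the conditional probabilities in the boxes by a total factor at most $\exp(Cr|\alpha||P|/S)$, which we include in $Y$.
\end{proof}

Since $2e^{-c_rS}$ decays faster than any power of $L$, the bound on $Y$ can be used for polynomially many patterns at once.

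The next lemma shows that the two sides of \eqref{eq:freeze} match when $u$ agrees with the phase. Let $\bar\gs_x$ be the average of $\gs$ over $x+\Pi_r$. For a section define
\[
\Cost^s_n:=\frac1S\sum_{x\in\Sigma_n}\cost^s_x,\qquad e^s_n:=|M_n-ms|+|\Cost^s_n-\kappa|,\qquad e_n:=\min(e_n^+,e_n^-).
\]

\begin{lemma}\label{lem:typical}
In the setting of Proposition~\ref{prop:phase}, let $u\in\{\pm1\}^V$ be random, with $\P(u_X\ne\varphi_X)\le\rho$. Then, for each orientation of the plates in $\cost$,
\begin{equation}\label{eq:typ1}
\E\,\cost_X^{u_X}\le\kappa+C\sqrt\rho+o(1),\qquad \E|\bar\gs_X-mu_X|\le2\rho+o(1).
\end{equation}
If $u$ takes a constant value $u_n$ on each section $\Sigma_n$, then
\begin{equation}\label{eq:typ2}
\frac1\ell\sum_n\E\,e_n^{u_n}\le C\sqrt\rho+o(1).
\end{equation}
In particular, if \eqref{eq:entbc} holds, then
\begin{equation}\label{eq:typ3}
\frac1\ell\sum_n\E\,\nu(e_n)\le C\sqrt{L/\ell}+o(1).
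\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:phase}(2) and uniform integrability, as $L\to\infty$,
\[
\E\,\cost_X^{\varphi_X}\to\kappa_r',\qquad\E\big[\cost_X^{\varphi_X}-\underline\cost_X^{\varphi_X}\big]\to\kappa'_r-\kappa_r,\qquad\E|\bar\gs_X-m\varphi_X|\to\Q^+|\bar\gs_0-m| .
\]
The last two limits vanish as $r\to\infty$, by Lemma~\ref{lem:kappa} and because $\Q^+$ is mixing. Replacing $\varphi_X$ by $u_X$ changes the first two expectations by at most $C\sqrt\rho$, by the Cauchy-Schwarz inequality, and the third by at most $2\rho$. This proves \eqref{eq:typ1}.

For \eqref{eq:typ2}, note that $M_n$ is the average of $\bar\gs_x$ over $\Sigma_n$, and that $\cost-\underline\cost$ is non-negative. Moreover, for both signs $s$, the average of $\underline\cost^s_x$ over $\Sigma_n$ tends to $\kappa_r$ in $L^2$.

For \eqref{eq:typ3}, let $u_n$ be the majority value of $\varphi$ on $\Sigma_n$. By \eqref{eq:poinc} and Proposition~\ref{prop:phase}(1), we may take $\rho=CL\,\E|\partial\varphi|/|V|\le CL/\ell$.
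\end{proof}

When $V$ is obtained by closing a segment of the cylinder, $e_n$ has the same value on the torus and on the cylinder unless $\Sigma_n$ is within distance $r+1$ of the ends.

\subsection{Proof of Proposition~\ref{prop:sections}}

Apply \eqref{eq:typ3} to the marginal of $\mu_L$ on $\ell=S$ sections. By stationarity, $\E\mu_L(e_n)=o(1)$ for every $n$. Fix $\theta'<\min(m,\theta/k)$. With probability $1-o(1)$ we have $e_{n_j}\le\theta'$ for every $j$. In that case the sign that realizes $e_{n_j}$ is $\widehat s_j$, and the first claim follows.

By Lemma~\ref{lem:freeze}, with $\P$-probability tending to one we have, for every $s$,
\[
\mu_L\big(\widehat s=s,\ e_{n_j}\le\theta'\text{ for all }j\big)\le e^{k(\kappa+\theta')S+o(S)}\,\mathsf p(s),\qquad\max\mathsf p\le e^{-k\kappa S+o(S)} .
\]
Sum the first inequality over the $s$ with $\mathsf p(s)<e^{-\theta S}\max\mathsf p$. By the second one, the total is at most $2^k\exp((k\theta'-\theta+o(1))S)$, which tends to zero. \qed

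\subsection{The free energy of a wall}

In this subsection $H=0$. By monotonicity in $n$,
\begin{equation}\label{eq:tauup}
\limsup_L\tau_L(n_L)\le\tau\qquad\text{whenever }n_L\to\infty .
\end{equation}
We prove that $\tau$ is positive, and that a wall cannot lower its free energy by using a long segment.

\begin{lemma}\label{lem:pos}
$\tau>0$.
\end{lemma}

\begin{proof}
Take the torus with $\ell=4L$, and let $I:=[L/4,3L/4]\cap\Z$. Let $E^{ss'}$ be the event that the average of $sM_n$ over $n\in I$ and the average of $s'M_n$ over $n\in I+2L$ are both at least $m/2$. Let $D^{ss'}$ be the event that $\gs\equiv s$ on $\Sigma_0\cup\Sigma_L$ and $\gs\equiv s'$ on $\Sigma_{2L}\cup\Sigma_{3L}$.

Apply Proposition~\ref{prop:phase} to $\nu=\mu_V$, and let $u$ be the majority value of $\varphi$ on $V$. By \eqref{eq:poinc} we have $\P(u\ne\varphi_X)\le CL/\sqrt{|V|}\to0$. The construction of $\varphi$ is translation invariant, so \eqref{eq:typ2} gives $\E e^u_n=o(1)$ for every $n$. Fix $\theta>0$. By symmetry, with $\P\otimes\mu_V$-probability at least $1/2-o(1)$, the event $E^{++}$ occurs and $\Cost^+_{jL}\le\kappa+\theta$ for $j=0,1,2,3$. The lower bound in \eqref{eq:freeze} and concentration yield
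\[
\E\log\mu_V(E^{++}\cap D^{++})\ge-4(\kappa+\theta)S-o(S).
\]
On $D^{ss'}$ the four segments decouple. By the symmetry of the field,
\[
\E\log\mu_V(E^{+-}\cap D^{+-})=\E\log\mu_V(E^{++}\cap D^{++})-2\tau_L(L)S .
\]
We remove $D^{+-}$ by the upper bound in \eqref{eq:freeze}, use \eqref{eq:tauup}, and let $\theta\to0$. This gives
\[
-\E\log\mu_V(E^{+-})\le(2\tau+o(1))S .
\]

The left-hand side is $\cH$ for $\nu:=\mu_V(\cdot|E^{+-})$. Let now $\varphi$ be the phase function of this measure. By \eqref{eq:typ1} with $u=\varphi$, the averages of $\varphi$ over $\{x_1\in I\}$ and over $\{x_1\in I+2L\}$ differ in mean by at least $1-o(1)$. Counting sign changes along the $S$ longitudinal lines, we see that this difference is at most $2|\partial\varphi|/S$. Hence $\E|\partial\varphi|\ge(1/2-o(1))S$, and Proposition~\ref{prop:phase}(1) gives $1/2\le2C\tau$.
\end{proof}

\begin{lemma}\label{lem:short}
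For every fixed integer $D\ge2$ we have $\lim_L\tau_L(DL)=\tau$.
\end{lemma}

\begin{proof}
By \eqref{eq:tauup} only the lower bound is needed. We cut the segment open along longitudinal seams, and use copies of it to tile a wide slab.

Set $n:=DL$ and fix $\theta>0$. Apply Proposition~\ref{prop:phase} to $\nu=\mu^{+-}_{0,n}$, so that $V$ consists of the sections $1,\dots,n-1$. Partition $V$ into a grid of cells with sides in $[\rho L,2\rho L]$, and let $u$ be the majority value of $\varphi$ in each cell. By \eqref{eq:poinc}, $\P(u_X\ne\varphi_X)\le C\rho$. For $y\in\Z/L\Z$ consider the seam
\[
P:=\{x\in V:\ x_i=y\text{ for some }i\ge2\},\qquad|P|=(d-1+o(1))DS .
\]
It is a disjoint union of boundedly many faces, each contained in a cell. By \eqref{eq:typ1} and averaging over $y$, if $\rho$ is small we can choose $y$ so that $\sum_{P}\cost_x^{u_x}$ has mean at most $(\kappa+\theta)|P|$. By Markov's inequality this sum is at most $(\kappa+2\theta)|P|$ with probability bounded away from zero. Since $u$ takes boundedly many values, the same is true for one deterministic $u$, which we now fix.

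Let $\Psi^{+-}$ be the mean logarithm of the partition function of $\mu^{+-}_{0,n}$ restricted to $\{\gs=u\text{ on }P\}$. Let $\Psi^{++}$ be that of $\mu^{++}_{0,n}$ restricted to $\{\gs\equiv+\text{ on }P\}$. The lower bound in \eqref{eq:freeze} with concentration, and the upper bound in \eqref{eq:freeze}, give respectively
\begin{equation}\label{eq:seam1}
\Psi^{+-}\ge\E F^{+-}_{0,n}-(\kappa+2\theta)|P|-o(S),\qquad\Psi^{++}\le\E F^{++}_{0,n}-\kappa|P|+o(S).
\end{equation}

Now take the segment of the same length $n$ and of width $kL$, with its own IID field, and extend the two patterns to it periodically. The seams cut it into $k^{d-1}$ boxes, each a copy of $V\setminus P$ with the same boundary condition. So the restricted partition functions have mean logarithms exactly $k^{d-1}\Psi^{+-}$ and $k^{d-1}\Psi^{++}$. We claim that letting $k\to\infty$ gives
\begin{equation}\label{eq:seam2}
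Sf^{+-}(n)\ge\Psi^{+-}+\kappa|P|-o(S),\qquad Sf^{++}(n)\le\Psi^{++}+\kappa|P|+o(S).
\end{equation}
The proportion of sites in $P^\circ$ is not changed by the periodic extension, so $\E Y\le k^{d-1}o(S)$ uniformly in $k$. The first inequality is then the upper bound in \eqref{eq:freeze}. For the second, begin by freezing to $+$ the single seam $\{x_i=y \bmod kL\text{ for some }i\ge2\}$. Its mean price is $O(k^{d-2}S)$, which disappears in the limit. What remains is a box of $\Z^d$ with plus boundary condition, whose Gibbs measure dominates $\mu^+$. So each $\cost_x^+$ has mean at most $\kappa'_r$. The lower bound in \eqref{eq:freeze} and Jensen's inequality give the claim.

From \eqref{eq:tau}, \eqref{eq:seam1} and \eqref{eq:seam2} we get
\[
\tau\le f^{++}(n)-f^{+-}(n)\le\tau_L(n)+2\theta(d-1)D+o(1),
\]
and $\theta$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:long}
Uniformly in $1\le n\le S$ we have $\tau_L(n)\ge\tau-C\sqrt{n/S}-o(1)$.
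\end{lemma}

\begin{proof}
Fix $\theta>0$ and a large integer $D$. The \emph{windows} are the segments $\{(i-1)DL<x_1<iDL\}$, for $i=1,\dots,k:=\lfloor n/DL\rfloor$. We may assume that $k\ge1$, by Lemma~\ref{lem:short} and monotonicity.

\smallskip\noindent\emph{Step 1: every window contains a section that can be frozen.}
For the $i$-th window let $\mu^\xi$ be the Gibbs measure with boundary condition $\xi$, and set
\[
\Theta_i:=\min_\xi\ \max_{b,s}\ \log\mu^\xi(\gs\equiv s\text{ on }\Sigma_b).
\]
Here $b$ ranges over the positions at distance at least $L$ from both ends of the window. Apply \eqref{eq:typ3} to $\nu=\mu^{\xi}$, where $\xi=\xi(h)$ attains the minimum. If $D$ is large, there is an admissible $b$ with $\E\nu(e_b)\le\theta/10$. With $\P$-probability at least $1/2$ we then have $\nu(\Cost^s_b\le\kappa+\theta)\ge1/4$ for one of the signs $s$. The lower bound in \eqref{eq:freeze} and concentration show that, with probability tending to one,
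\begin{equation}\label{eq:window}
\Theta_i\ge-(\kappa+2\theta)S\qquad\text{for all }i\le k .
\end{equation}

\smallskip\noindent\emph{Step 2: trapping the wall.}
Assume \eqref{eq:window}. Under $\mu^{+-}_{0,n}$ condition on the sections that bound the windows, so that the windows become independent. Let $(b_i,s_i)$ attain the maximum over $(b,s)$ in the $i$-th window. Set $(b_0,s_0):=(0,+)$ and $(b_{k+1},s_{k+1}):=(n,-)$. For some $i$ we have $s_i=+$ and $s_{i+1}=-$, and then $L\le b_{i+1}-b_i\le2DL$.

There are at most $(n+1)^2$ possible values for this pair of positions. So there is a pair $b<b'$, depending only on $h$, with $L\le b'-b\le2DL$ and
\[
\mathsf p_1:=\mu^{+-}_{0,n}\big(\gs\equiv+\text{ on }\Sigma_b,\ \gs\equiv-\text{ on }\Sigma_{b'}\big)\ge(n+1)^{-2}e^{-j(\kappa+2\theta)S}.
\]
Here $j\in\{1,2\}$ is the number of elements of $\{b,b'\}\setminus\{0,n\}$, and these elements are at distance at least $L$ from $0$ and $n$.

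Let $h^{(b')}$ be $h$ reversed on $\{x_1\ge b'\}$. Let $\mathsf p_2$ be the probability that $\gs\equiv+$ on $\Sigma_b\cup\Sigma_{b'}$, under $\mu^{++}_{0,n}$ with the field $h^{(b')}$. Both probabilities factorize over the segments delimited by $0,b,b',n$, and
\[
\log\frac{\mathsf p_1}{\mathsf p_2}=F^{+-}_{b,b'}-F^{++}_{b,b'}+F^{++}_{0,n}(h^{(b')})-F^{+-}_{0,n}(h).
\]
With probability tending to one, the following two bounds hold for all pairs $b,b'$ of the above kind at once. First, $\mathsf p_2\le e^{-j\kappa S+o(S)}$, by \eqref{eq:freeze}. Second, $F^{++}_{b,b'}-F^{+-}_{b,b'}\ge(\tau-\theta)S$, by concentration and because $\tau_L(b'-b)\ge\tau_L(2DL)\to\tau$. Hence, with probability tending to one,
\[
\max_{b'\le n}F^{++}_{0,n}(h^{(b')})-F^{+-}_{0,n}(h)\ge(\tau-6\theta)S .
\]
The left-hand side is always at least $-2\beta S$, as one sees by taking $b'=n$. So its mean is at least $(\tau-6\theta-o(1))S$.

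By \eqref{eq:DZ}, the process $b'\mapsto F^{++}_{0,n}(h^{(b')})$ has sub-Gaussian increments for the distance $C\sqrt{S|b'-b''|}$. Dudley's entropy bound gives
\[
\E\max_{b'\le n}F^{++}_{0,n}(h^{(b')})\le\E F^{++}_{0,n}+C\sqrt{nS},
\]
and the lemma follows since $\theta$ is arbitrary.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:segments}}

The positivity of $m$ and of $\tau$ has been proven in Proposition~\ref{prop:two} and Lemma~\ref{lem:pos}. Let $n:=b-a=\lfloor\delta S\rfloor$.

\subsubsection{Proof of \eqref{eq:offdiag}}
A uniform field $\alpha'/S$ with $|\alpha'|\le|\alpha|$ changes the free energies of a segment of length at most $n$ by at most $|\alpha|\delta S$. By \eqref{eq:tauup} and Lemma~\ref{lem:long}, the mean of $(F^{s,s}_{a,b}-F^{s,-s}_{a,b})/S$ is therefore within $C\sqrt\delta+o(1)$ of $\tau$. This variable depends on at most $\delta S^2$ fields, so \eqref{eq:conc} gives \eqref{eq:offdiag}.

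\subsubsection{A short segment with plus ends is in the plus phase}
Let $\mu:=\mu^{++}_{a,b}$, with the uniform field $\alpha'/S$, and let $a+L\le k\le b-L$. Then
\[
\log\frac{\mu(\gs\equiv-\text{ on }\Sigma_k)}{\mu(\gs\equiv+\text{ on }\Sigma_k)}=\big(F^{+-}_{a,k}-F^{++}_{a,k}\big)+\big(F^{-+}_{k,b}-F^{++}_{k,b}\big)-2\gep h(\Sigma_k)-2\alpha' .
\]
By Lemma~\ref{lem:long} the mean of the right-hand side is at most $-(2\tau-C\sqrt\delta-o(1))S$. By \eqref{eq:conc}, for small $\delta$ the right-hand side is at most $-\tau S$ outside an event of probability $e^{-c/\delta}$. On the other hand, the two bounds in \eqref{eq:freeze} give, with probability tending to one,
\[
\mu\big(\Cost^-_k\le\kappa+\tau/2\big)\le e^{\tau S/2+o(S)}\,\frac{\mu(\gs\equiv-\text{ on }\Sigma_k)}{\mu(\gs\equiv+\text{ on }\Sigma_k)} .
\]
Hence $\E\mu(e^-_k\le\tau/2)\le e^{-c/\delta}+o(1)$. By \eqref{eq:typ3}, and since $L/n\to0$, the average over $k$ of $\E\mu(e_k)$ is $o(1)$. Therefore
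\begin{equation}\label{eq:plus}
\frac1n\sum_{a<k<b}\E\,\mu\big(|M_k-m|\big)\le Ce^{-c/\delta}+o(1).
\end{equation}

\subsubsection{Proof of \eqref{eq:diag}}
The derivative of $F^{++}_{a,b}$ with respect to $\alpha'$ is $\sum_k\mu(M_k)$. By \eqref{eq:plus} and dominated convergence, switching on the field $\alpha/S$ adds $\alpha mn$ to $F^{++}_{a,b}$, with an error whose $L^1$ norm is at most $(Ce^{-c/\delta}+o(1))S$. By symmetry it subtracts the same amount from $F^{--}_{a,b}$. This accounts for the drift of $W_L$, so we may assume that $\alpha=0$.

Let $\mathcal J$ be the set of $j$ for which $\Lambda^{(j)}$ is contained in the segment. These cubes cover all but $O(L^d)$ of its sites. Set
\[
R(h):=F^{++}_{a,b}-\sum_{j\in\mathcal J}\log Z^+_{\Lambda^{(j)}} .
\]
Let $h'$ be an independent copy of $h$, and $\Delta_x:=h'_x-h_x$. When $h_x$ is replaced by $h'_x$, the logarithm of a partition function increases by $\psi(v,\Delta_x)$, where $v$ is the Gibbs mean of $\gs_x$ and
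\[
\psi(v,\Delta):=\log\big(\cosh\gep\Delta+v\sinh\gep\Delta\big),\qquad|\psi|\le\gep|\Delta|,\qquad|\partial_v\psi|\le e^{2\gep|\Delta|}.
\]
For $x\in\Lambda^{(j)}$ with $j\in\mathcal J$, set $d_x:=\mu^+_{\Lambda^{(j)}}(\gs_x)-\mu^{++}_{a,b}(\gs_x)$. By Holley's inequality $d_x\in[0,2]$. The average of $\E\mu^+_{\Lambda^{(j)}}(\gs_x)$ over a cube tends to $m$. So, by \eqref{eq:plus}, the average of $\E d_x$ is at most $Ce^{-c/\delta}+o(1)$. The Efron-Stein and Cauchy-Schwarz inequalities now give, with a smaller $c$,
\[
\Var R\le CL^d+C\sum_x(\E d_x)^{1/2}\le\big(Ce^{-c/\delta}+o(1)\big)S^2 .
\]
Finally,
\[
\tfrac12\big(F^{++}_{a,b}-F^{--}_{a,b}\big)-\sum_{j\in\mathcal J}X_j=\tfrac12\big(R(h)-R(-h)\big),
\]
and the right-hand side has $L^2$ norm at most $(\Var R)^{1/2}$. The sum $\sum_{\mathcal J}X_j$ differs from $S(W_L(b/S)-W_L(a/S))$ by $O(L^{d/2})=o(S)$ in $L^2$. This proves \eqref{eq:diag}.

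\subsubsection{The variance $\vartheta^2$}
Let $\mathcal F_x$ be generated by the fields $h_y$ with $y\le x$ in the lexicographic order of $\Z^d$, and set
\[
\Xi:=\tfrac12\big(\psi(\mu^+(\gs_0),\Delta_0)-\psi(\mu^-(\gs_0),\Delta_0)\big).
\]
Let $\Xi_x^L$ be the increase of $X_0$ when $h_x$ is replaced by $h_x'$. The martingale increments of $X_0$ are the variables $-\E[\Xi^L_x|\mathcal F_x]$, $x\in\Lambda^{(0)}$. We have $|\Xi^L_x|\le\gep|\Delta_x|$. When the distance from $x$ to the boundary of the cube diverges, the translate of $\Xi^L_x$ to the origin converges to $\Xi$ in $L^2$. Hence
\[
L^{-d}\Var(X_0)\longrightarrow\vartheta^2=\E\big[\E[\Xi|\mathcal F_0]^2\big]<\infty .
\]
Exchanging $h_x$ and $h'_x$ reverses the sign of $\Xi^L_x$. Passing to the limit, we get $\E[h_0\Xi]=-\frac12\E[\Delta_0\Xi]$. The product $\Delta_0\Xi$ is non-negative, and it is positive when $\Delta_0\ne0$ and $\mu^+(\gs_0)>\mu^-(\gs_0)$. This event has positive probability, because $m>0$ and $h_0'$ is non-degenerate and independent of $h$. So $\E[h_0\Xi]\neq0$, and $\vartheta>0$. The proof of Proposition~\ref{prop:segments} is complete. \qed

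\appendix

\section{A Gaussian estimate on the torus}\label{sec:app}

The following is a version of the estimate of \cite{Cha,FFS} for many contours in an elongated torus. Let $V$ be as in Section~\ref{sec:phases}, $p=2d^2$, and let $(g_x)_{x\in V}$ be IID standard Gaussian variables.

\begin{lemma}\label{lem:gauss}
Let $1\le R\le L$ and $N\ge|V|R^{-p}+\sqrt{|V|}$. Let $\mathcal G$ be the family of sets $G\subset V$ with $|G|\le N$ whose connected components all have at least $R$ sites. Let $\mathcal A$ be the family of sets $A\subset V$ for which some $G\in\mathcal G$ touches every boundary edge of $A$. Then $\E\max_{A\in\mathcal A}g(A)\le CN$, with $C=C(d)$.
\end{lemma}

\begin{proof}
We may assume that $N\le|V|$. Identify $V$ with $[0,\ell)\times[0,L)^{d-1}$, and choose $J$ with $2L\le2^J<4L$. Let $\mathcal P_J$ be a partition of $V$ into slabs with full cross-section and length in $[L,2L]$. Obtain $\mathcal P_{k-1}$ from $\mathcal P_k$ by halving all the sides larger than one, as evenly as possible. The cells of $\mathcal P_k$ have sides comparable to $2^k$, and those of $\mathcal P_0$ are single sites. If $\pi_k$ denotes averaging over the cells of $\mathcal P_k$, then
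\begin{equation}\label{eq:haar}
g(A)=\langle\pi_Jg,\ind_A\rangle+\sum_{k=1}^J\big\langle(\pi_{k-1}-\pi_k)g,\ \ind_A-\pi_k\ind_A\big\rangle .
\end{equation}
A set $A\in\mathcal A$ has at most $2dN$ boundary edges.

Let $a_i$ be the density of $A$ in the $i$-th slab. Applying \eqref{eq:poinc} to unions of two consecutive slabs, we get $\sum_i|a_{i+1}-a_i|\le CN/S$. By summation by parts, the first term of \eqref{eq:haar} is at most $1+CN/S$ times the largest absolute partial sum of $g$ over the slabs. The latter has mean at most $2\sqrt{|V|}$. Since $\sqrt{|V|}\le\min(N,S)$, this term contributes at most $CN$.

For $Q\in\mathcal P_k$ set $g_Q:=2^{kd/2}\max_Q|(\pi_{k-1}-\pi_k)g|$. For fixed $k$ these variables are independent, and $\E e^{g_Q}\le C$. The $\ell^1(Q)$ norm of $\ind_A-\pi_k\ind_A$ is at most $C2^{kd}$, and it vanishes unless $Q$ meets $G$. By \eqref{eq:poinc} the sum of these norms is at most $C2^kN$. For any $t>0$, the $k$-th term of \eqref{eq:haar} is therefore at most
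\[
Ctk\,2^{-k(d-2)/2}N+C2^{kd/2}T_k,\qquad T_k:=\max_{G\in\mathcal G}\sum_{Q\in\mathcal P_k:\,Q\cap G\ne\emptyset}(g_Q-tk)_+ .
\]
The first part is summable in $k$ because $d\ge3$. It remains to show that $\E T_k\le C2^{-kd}N$ for a large constant $t=t(d)$.

If $2^{kd}>\sqrt R$ we sum over all the cells. Since $|V|\le NR^p\le N2^{2pkd}$, we obtain $\E T_k\le CN2^{2pkd}e^{-tk}$, which is enough.

If $2^{kd}\le\sqrt R$ we use the coarser partition $\mathcal P_{kd}$. For one of its cells $Q'$, let $Y_{Q'}$ be the sum of $(g_Q-tk)_+$ over the cells $Q\subset Q'$ of $\mathcal P_k$. These variables are independent, and for large $t$
\[
\E e^{Y_{Q'}}\le(1+Ce^{-tk})^{C2^{kd^2}}\le e .
\]
A connected set of $n\ge R$ sites meets at most $Cn2^{-kd}$ cells of $\mathcal P_{kd}$, and these cells form a connected family. So $G\in\mathcal G$ meets at most $CN2^{-kd}$ of them. To specify which ones, we first choose a site in each of the at most $N/R$ components of $G$. The number of ways to do so is at most
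\[
\exp\Big(\frac NR\log\frac{e|V|R}N\Big)\le\exp\Big(\frac NR\log(eR^{p+1})\Big)\le\exp\big(CN2^{-kd}\big).
\]
We then choose connected families of cells around these sites, of total size at most $CN2^{-kd}$. This can also be done in at most $\exp(CN2^{-kd})$ ways. Hence $\E e^{T_k}\le\exp(CN2^{-kd})$, and Jensen's inequality concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M.~Aizenman and J.~Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Commun. Math. Phys. 130 (1990).

\bibitem{Bod05} T.~Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Relat. Fields 132 (2005).

\bibitem{Bod06} T.~Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Relat. Fields 135 (2006).

\bibitem{BIV} T.~Bodineau, D.~Ioffe and Y.~Velenik, \emph{Rigorous probabilistic analysis of equilibrium crystal shapes}, J. Math. Phys. 41 (2000).

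\bibitem{BI} C.~Borgs and J.~Z.~Imbrie, \emph{Finite-size scaling and surface tension from effective one dimensional systems}, Commun. Math. Phys. 145 (1992).

\bibitem{BK} J.~Bricmont and A.~Kupiainen, \emph{Phase transition in the 3d random field Ising model}, Commun. Math. Phys. 116 (1988).

\bibitem{COPV} M.~Cassandro, E.~Orlandi, P.~Picco and M.~E.~Vares, \emph{One-dimensional random field Kac's model: localization of the phases}, Electron. J. Probab. 10 (2005).

\bibitem{Cha} J.~Chalker, \emph{On the lower critical dimensionality of the Ising model in a random field}, J. Phys. C 16 (1983).

\bibitem{CMR} L.~Chayes, J.~Machta and O.~Redner, \emph{Graphical representations for Ising systems in external fields}, J. Stat. Phys. 93 (1998).

\bibitem{CGH1} O.~Collin, G.~Giacomin and Y.~Hu, \emph{Infinite disorder renormalization fixed point for the continuum random field Ising chain}, arXiv:2305.12413.

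\bibitem{CGH2} O.~Collin, G.~Giacomin and Y.~Hu, \emph{The random field Ising chain domain-wall structure in the large interaction limit}, arXiv:2401.03927.

\bibitem{DLX} J.~Ding, Y.~Liu and A.~Xia, \emph{Long range order for three-dimensional random field Ising model throughout the entire low temperature regime}, Invent. Math. (2024), arXiv:2209.13998.

\bibitem{DZ} J.~Ding and Z.~Zhuang, \emph{Long range order for random field Ising and Potts models}, Commun. Pure Appl. Math. 77 (2024).

\bibitem{DGR} H.~Duminil-Copin, S.~Goswami and A.~Raoufi, \emph{Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature}, Commun. Math. Phys. 374 (2020), arXiv:1808.00439.

\bibitem{Fag} A.~Faggionato, \emph{The alternating marked point process of $h$-slopes of drifted Brownian motion}, Stoch. Process. Appl. 119 (2009).

\bibitem{F92} D.~S.~Fisher, \emph{Random transverse field Ising spin chains}, Phys. Rev. Lett. 69 (1992).

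\bibitem{F95} D.~S.~Fisher, \emph{Critical behavior of random transverse-field Ising spin chains}, Phys. Rev. B 51 (1995).

\bibitem{FFS} D.~S.~Fisher, J.~Fr\"ohlich and T.~Spencer, \emph{The Ising model in a random magnetic field}, J. Stat. Phys. 34 (1984).

\bibitem{FLDM} D.~S.~Fisher, P.~Le Doussal and C.~Monthus, \emph{Nonequilibrium dynamics of random field Ising spin chains: exact results via real space renormalization group}, Phys. Rev. E 64 (2001).

\bibitem{Imb} J.~Z.~Imbrie, \emph{The ground state of the three-dimensional random-field Ising model}, Commun. Math. Phys. 98 (1985).

\bibitem{IM} Y.~Imry and S.-K.~Ma, \emph{Random-field instability of the ordered state of continuous symmetry}, Phys. Rev. Lett. 35 (1975).

\bibitem{NP} J.~Neveu and J.~Pitman, \emph{Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion}, S\'eminaire de Probabilit\'es XXIII, Lecture Notes in Math. 1372, Springer, 1989.

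\bibitem{OP} E.~Orlandi and P.~Picco, \emph{One-dimensional random field Kac's model: weak large deviations principle}, Electron. J. Probab. 14 (2009).

\bibitem{Pis} A.~Pisztora, \emph{Surface order large deviations for Ising, Potts and percolation models}, Probab. Theory Relat. Fields 104 (1996).

\bibitem{PF} V.~Privman and M.~E.~Fisher, \emph{Finite-size effects at first-order transitions}, J. Stat. Phys. 33 (1983).

\bibitem{SMQ} R.~B.~Stinchcombe, E.~D.~Moore and S.~L.~A.~de Queiroz, \emph{Scaling treatment of the random-field Ising model}, Europhys. Lett. 35 (1996).

\bibitem{Tal} M.~Talagrand, \emph{Regularity of Gaussian processes}, Acta Math. 159 (1987).

\end{thebibliography}

\end{document}
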